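\documentclass[11pt, leqno, letterpaper]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Growth Rate of the Periodic Stochastic Heat Equation]{On the growth
rate of the moments of the stochastic heat equation on a circle}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider the stochastic heat equation with multiplicative space-time white
noise on a circle of length $L$. Its logarithm solves the periodic KPZ
equation. We study the growth rates (Lyapunov exponents)
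$\lambda(q,L)=\lim_{t\to\infty}\frac1t\log\E[Z(t,0)^q]$ for all real $q$.
We show that they exist and are analytic in $q$, and that for $q<0$ they are
given by a variational problem for a one-dimensional gas with pair
interaction. The Euler-Lagrange equation of the gas determines the large time
behavior of every cumulant of the KPZ height. As $L\to\infty$ the rescaled
exponent converges on the whole real line to the Derrida-Lebowitz function.
This proves predictions made by Brunet and Derrida with the replica method.
\end{abstract}

\maketitle

\section{Introduction}

Multiplicative noise is a standard description of growth in a fluctuating
environment. If the growing quantity also diffuses in space, one arrives at
the stochastic heat equation
\begin{equation}\label{SHE}
\partial_tZ=\tfrac12\partial_x^2Z+\xi Z\,,
\end{equation}
where $\xi$ is space-time white noise and the product is taken in the It\^o
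sense. The field $\log Z$ is the Hopf-Cole solution of the
Kardar-Parisi-Zhang (KPZ) equation, and it is also the free energy of a
directed polymer in a random medium. In this paper $x$ belongs to the circle
$\R/L\mathbb Z$. We are interested in the Lyapunov exponents
\begin{equation}\label{lambdadef}
\lambda(q,L)=\lim_{t\to\infty}\frac1t\log\E[Z(t,0)^q]\,,\qquad q\in\R\,.
\end{equation}
They govern the large deviations of the KPZ height, and their derivatives at
$q=0$ are the growth rates of its cumulants.

On the real line the exponent is $(q^3-q)/24$ for all $q>0$, see \cite{DT}.
On the circle, if $q$ is a positive integer, averaging over the noise shows
that $-\lambda(q,L)$ is the ground state energy of $q$ bosons with contact
attraction. Brunet and Derrida \cite{BD} continued this energy formally to
non-integer $q$. They obtained expressions for the first cumulants, and
predicted that for large $L$ and $q$ of order $L^{-1/2}$ the exponent is
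described by the scaling function found by Derrida and Lebowitz for the
totally asymmetric exclusion process \cite{DL,DA}. The same function was
derived for partial asymmetry in \cite{LK}. Functional equations for the
current cumulants of the exclusion process were developed by Prolhac and
Mallick \cite{PM,Prolhac}. Barraquand and Le Doussal \cite{BLD} obtained an
integral equation of the type (\ref{EL}) below by a formal KPZ limit of such
equations, in their study of the problem on an interval.

The rigorous results concern typical fluctuations. Gu and Komorowski
\cite{GK} proved a law of large numbers and a central limit theorem for
$\log Z$. Dunlap, Gu and Komorowski \cite{DGK} expressed the limiting variance
through Brownian bridges and showed that it is of order $L^{-1/2}$. We refer
to \cite{GKsurvey} for a survey. To our knowledge, no cumulant beyond the
second and no exponent of negative or fractional order has been computed
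rigorously.

Our result resembles one of Pirjol and Zhu \cite{PZ}. For a scalar
recursion with log-normal noise, they identified the growth rate of the
moments with the thermodynamic potential of a one-dimensional lattice gas in a
mean-field limit. That potential solves a variational problem built from a
one-body energy, a pair interaction and the entropy of the occupation numbers,
and it is computed from the Euler-Lagrange equation. We show that (\ref{SHE})
has a description of the same type. In \cite{PZ} the gas comes from averaging
over the noise, which here is possible only for positive integer $q$. We reach
it instead through the exclusion process, whose Bethe equations become the
Euler-Lagrange equation of the gas. The mass of the gas is then $-q$, and it
need not be an integer. The convexity of its free energy allows us to follow
the solution along the whole negative axis.

Section~\ref{LyapSec} states the existence of the Lyapunov exponent and the
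variational formula. The variational problem is solved in
Section~\ref{VarSec}. In Section~\ref{GasSec} we compute the Lyapunov
exponents of the exclusion process, and in Section~\ref{LimitSec} we pass to
the continuum and complete the proof of the formula. The cumulants are the
subject of Section~\ref{CumSec}, and the limit $L\to\infty$ that of
Section~\ref{LargeSec}. Two technical proofs are given in the appendices.

\section{Lyapunov Exponent and Large Deviations}\label{LyapSec}

Let $K^{(t)}(x,x')$ be the solution of (\ref{SHE}) started from $\delta_{x'}$.
We use the following known facts, see \cite{GK}. The kernel $K^{(t)}$ is
continuous and strictly positive. The kernels of consecutive time intervals
are independent and compose by integration. For every $p>0$,
\begin{equation}\label{kernelbound}
\sup_{1\le t\le2}\E\Big[(\sup K^{(t)})^p+(\inf K^{(t)})^{-p}\Big]<\infty\,.
\end{equation}

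\begin{theorem}\label{AnalyticThm}
Let $Z(0,\cdot)$ be a probability measure on the circle. The limit
(\ref{lambdadef}) exists for every real $q$, does not depend on the initial
condition, and is real analytic in $q$ on $\R$. The $j$th cumulant of
$\log Z(t,0)$ equals $c_j(L)t+O(1)$ as $t\to\infty$, where
$c_j(L)=\partial_q^j\lambda(0,L)$. Moreover $\frac1t\log Z(t,0)$ satisfies a
large deviations principle with speed $t$ and rate function
$\sup_q\{qx-\lambda(q,L)\}$.
\end{theorem}

\begin{proof}
See Appendix~\ref{app1}.
\end{proof}

We turn to the value of the exponent. For a function $u$ on $\R$ we write
\[
\av u=\int_\R u(k)\frac{dk}{2\pi}\,,\qquad
(V*u)(k)=\int_\R V(k-k')u(k')\frac{dk'}{2\pi}\,,
\]
where
\begin{equation}\label{Vdef}
V(k)=2\int_0^\infty\frac{1-\cos kt}{e^t-1}\,dt
=2\sum_{l\ge1}\frac{k^2}{l(l^2+k^2)}\,.
\end{equation}
For $m>0$ let $\mathcal G_m$ be the set of measurable functions
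$f:\R\times(0,\infty)\to[0,1]$ such that $(k^2+y)f(k,y)$ is integrable and
$g(k)=\int_0^\infty f(k,y)dy$ satisfies $\av g=m$. With
$I(x)=x\log x+(1-x)\log(1-x)$, define
\begin{equation}\label{Fdef}
\mathcal F[f]=\Big\langle\int_0^\infty
\Big\{\Big(\frac{Lk^2}{2}+y\Big)f+I(f)\Big\}dy\Big\rangle
-\frac12\av{g\,(V*g)}\,.
\end{equation}

\begin{theorem}\label{VarThm}
For all $m>0$ and $L>0$ the functional $\mathcal F$ has a unique minimizer in
$\mathcal G_m$, and
\begin{equation}\label{varformula}
\lambda(-m,L)=\frac m{24}+\frac{\partial}{\partial L}
\min_{f\in\mathcal G_m}\mathcal F[f]\,.
\end{equation}
\end{theorem}

The proof is completed in Section~\ref{LimitSec}. By
Theorem~\ref{AnalyticThm}, formula (\ref{varformula}) determines
$\lambda(q,L)$ for all real $q$.

\begin{remark}
The functional (\ref{Fdef}) is the free energy of a lattice gas with
occupation probability $f$, one-body energy $Lk^2/2+y$ and pair potential
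$-V(k-k')$. The variable $y$ can be integrated out, which leaves a gas on the
line with density $g$. The structure is that of the functional in \cite{PZ}.
There the interaction is attractive, and competing optimizers produce a phase
transition. Here it is repulsive and the optimizer is unique.
\end{remark}

\section{The Variational Problem}\label{VarSec}

Put $\Psi(k)=e^{-Lk^2/2}$. Varying $f$ at fixed mass, with a Lagrange
multiplier $\log|\zeta|$, gives
\begin{equation}\label{ELf}
\log\frac{f}{1-f}=\log|\zeta|-y-\frac{Lk^2}{2}+V*g\,.
\end{equation}
Solving for $f$ and integrating over $y$ we obtain
$e^g-1=|\zeta|\Psi e^{V*g}$. In terms of $U=-g$, $q=-m$ and $\zeta<0$, the
Euler-Lagrange equation takes the form
\begin{equation}\label{EL}
1-e^{-U}=\zeta\,\Psi\,e^{-V*U}\,,\qquad\av U=q\,.
\end{equation}
This is an equation for the pair $(U,\zeta)$, and it makes sense for both
signs of $q$. It resembles the thermodynamic equation of Yang and Yang
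\cite{YY}, and like them we will exploit convexity.

We need two properties of $V$, both immediate from (\ref{Vdef}). First,
$|V'|\le\pi^2/3$. Second, if $v$ is real, $(1+|k|)v$ is integrable and
$\av v=0$, then
\begin{equation}\label{posdef}
-\av{v\,(V*v)}=2\int_0^\infty\frac{|\av{ve^{ikt}}|^2}{e^t-1}\,dt\ge0\,.
\end{equation}

\subsection{Solution of the Euler-Lagrange equation}

Let $X$ be the Banach algebra of even continuous functions $\R\to\mathbb C$
with finite norm $\|U\|=\sup(1+k^2)^2|U(k)|$. Since
$|V*U|\le C\|U\|(1+|k|)$, the map
\[
\Phi(U,\zeta)=\big(1-e^{-U}-\zeta\Psi e^{-V*U},\ \av U\big)
\]
is holomorphic on $X\times\mathbb C$ and bounded on bounded sets. Equation
(\ref{EL}) reads $\Phi=(0,q)$. We call a solution \emph{nondegenerate} if the
derivative $D\Phi$ is invertible there. The next lemma lets us vary the data
$(\Psi,V)$.

\begin{lemma}\label{StabLemma}
Let $\Psi_j,V_j$, $j\le\infty$, be even real continuous functions with
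$0\le\Psi_j\le e^{-ak^2}$, $V_j(0)=0$ and $\Lip V_j\le C$, for some $a,C>0$.
Assume that $(\Psi_j,V_j)\to(\Psi_\infty,V_\infty)$ locally uniformly. Suppose
that (\ref{EL}) with data $(\Psi_\infty,V_\infty)$ has a continuous family of
nondegenerate solutions, indexed by $q$ in a compact interval or disc.

Then there is $\delta>0$ such that, for large $j$, the equation with data
$(\Psi_j,V_j)$ has exactly one solution within distance $\delta$ of each
member of the family, with the same $q$. This solution is nondegenerate and
analytic in $q$. It is real when the given solution is real, and it converges
to the given solution uniformly in $q$.
\end{lemma}

\begin{proof}
For $U$ in a bounded subset of $X$, the functions $V_j*U$ converge to
$V_\infty*U$ uniformly in $U$ and locally uniformly in $k$, and they are
bounded by a multiple of $1+|k|$. The Gaussian bound on $\Psi_j$ then gives
$\Phi_j\to\Phi_\infty$ uniformly on bounded sets. By Cauchy's estimates the
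derivatives converge as well. The inverse of $D\Phi_\infty$ is bounded along
the compact family, so the inverse function theorem applies in balls of a
fixed radius. Reality follows from uniqueness.
\end{proof}

\begin{proposition}\label{ExistProp}
There is $q_0>0$ such that (\ref{EL}) has a real analytic family of real
nondegenerate solutions for $q\in(-\infty,q_0)$, equal to $(0,0)$ at $q=0$.
For $q=-m<0$ the function $f$ defined by (\ref{ELf}) with $g=-U$ is the unique
minimizer of $\mathcal F$ in $\mathcal G_m$, and
\begin{equation}\label{envelope}
\frac{\partial}{\partial L}\min_{\mathcal G_m}\mathcal F=\frac12\av{k^2g}\,.
\end{equation}
\end{proposition}

\begin{proof}
At $(0,0)$ the derivative is $(v,\eta)\mapsto(v-\eta\Psi,\av v)$, which is
invertible. This gives the family for $q$ near $0$.

Let $(U,\zeta)$ be any real solution with $q=-m<0$. Since $U$ has the sign of
$\zeta$, we have $\zeta<0$ and $g_*=-U>0$. Define $f_*$ by (\ref{ELf}). Its
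integral over $y$ is $g_*$. For $f\in\mathcal G_m$ we have
\begin{align*}
\mathcal F[f]-\mathcal F[f_*]
={}&\Big\langle\int_0^\infty\{I(f)-I(f_*)-I'(f_*)(f-f_*)\}dy\Big\rangle\\
&-\frac12\av{(g-g_*)\,V*(g-g_*)}\,,
\end{align*}
because the remaining linear terms add up to $\log|\zeta|\av{g-g_*}=0$. By the
strict convexity of $I$ and (\ref{posdef}), $f_*$ is the unique minimizer. In
particular there is at most one real solution for each $q<0$.

Next we check that such a solution is nondegenerate. The first component of
$D\Phi(v,\eta)$ is
\[
e^{g_*}v-(e^{g_*}-1)\big(V*v+\eta/|\zeta|\big)\,.
\]
The second term defines a compact operator, since $g_*$ has Gaussian decay.
Hence $D\Phi$ is Fredholm of index zero. A real element of its kernel
satisfies
\[
\frac{v}{1-e^{-g_*}}-V*v=\frac\eta{|\zeta|}\,,\qquad\av v=0\,.
\]
Multiplying by $v$, integrating and using (\ref{posdef}), we find $v=0$, and
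then $\eta=0$. Thus the set of $m>0$ for which a solution exists is open.

This set is also closed in $(0,\infty)$. The function $b=\log(e^{g_*}-1)$
satisfies $|b'(k)+Lk|\le4m$, so that
\[
|b(k)-b(0)+Lk^2/2|\le4m|k|\,.
\]
As $b\le g_*\le e^b$ and $\av{g_*}=m$, the value $b(0)$ stays bounded when $m$
ranges over a compact subset of $(0,\infty)$. The solutions are then
equicontinuous and have a common Gaussian bound, and $\zeta$ is bounded. They
therefore form a relatively compact set in $X\times\R$. We conclude that a
solution exists for every $m>0$, and it is analytic in $m$ by nondegeneracy.

Finally, $\mathcal F[f]$ is affine in $L$ with slope $\frac12\av{k^2g}$, and
the optimal $g$ is continuous in $L$ by Lemma~\ref{StabLemma}. This gives
(\ref{envelope}).
\end{proof}

From now on $q_0=q_0(L)\in(0,\infty]$ denotes the largest value for which the
family in Proposition~\ref{ExistProp} exists. Our main formula is the
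following. Together with Proposition~\ref{ExistProp} it implies
Theorem~\ref{VarThm}.

\begin{theorem}\label{MainThm}
For all $L>0$ and $q<q_0(L)$,
\begin{equation}\label{main}
\lambda(q,L)=-\frac q{24}-\frac12\av{k^2U}\,.
\end{equation}
\end{theorem}

\section{The Lattice Gas}\label{GasSec}

Let $N=2M$ and
\[
\eps=\sqrt{L/N}\,,\quad s=e^{-\eps}\,,\quad\tau=s^2\,,\quad
r_\pm=\frac{e^{\pm\eps}}{2\eps^4}\,,\quad
\omega=\frac{\cosh\eps-1}{\eps^4}\,.
\]
We consider $M$ particles on $\mathbb Z/N\mathbb Z$. Each jumps to the right at
rate $r_+$ and to the left at rate $r_-$, provided the target site is empty.
The height function $h(t,x)$ has increments $h(t,x)-h(t,x-1)=\eps$ at occupied
sites and $-\eps$ at empty sites. A jump to the right lowers a local maximum
of $h$ by $2\eps$, and a jump to the left raises a local minimum by $2\eps$.
We start from $h(0,x)=0$ for even $x$ and $h(0,x)=\eps$ for odd $x$, and set
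\[
H_t=h(t,0)+\omega t\,,\qquad
\lambda_N(q)=\lim_{t\to\infty}\frac1t\log\E[e^{qH_t}]\,.
\]

Lift the positions to integers $x_1<\dots<x_M<x_1+N$. The generator preserves
the finite-dimensional space of functions satisfying
\begin{equation}\label{twist}
\psi(x_2,\dots,x_M,x_1+N)=\tau^q\,\psi(x_1,\dots,x_M)\,.
\end{equation}
On this space it is an irreducible matrix with nonnegative off-diagonal
entries, analytic in $q$. Its positive eigenfunction is comparable to
$\exp(-2\eps q\sum_ix_i/N)$, and $h(t,0)+2\eps\sum_ix_i(t)/N$ is bounded in
$t$. Therefore $\lambda_N(q)-\omega q$ is its Perron-Frobenius eigenvalue. In
particular $\lambda_N$ is real analytic on $\R$.

The lattice analogues of $\Psi$ and $V$ are
\begin{equation}\label{latticedata}
\Psi_\eps(k)=\cos^N(\eps k)\,\mathbf 1_{\{|k|\le\pi/(2\eps)\}}\,,\qquad
V_\eps(k)=4\eps\sum_{l\ge1}\frac{1-\cos(2\eps lk)}{e^{2\eps l}-1}\,.
\end{equation}

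\begin{proposition}\label{BetheProp}
Let $q\mapsto(U,\zeta)$ be a real analytic family of real solutions of
(\ref{EL}) with data $(\Psi_\eps,V_\eps)$. Assume that it is defined on an
interval around $0$ and vanishes at $q=0$. On this interval,
\begin{equation}\label{latticeformula}
\lambda_N(q)=\omega q-\frac{\sinh\eps}{2\eps^3}
\Big\langle\frac{U}{\cos^2\eps k}\Big\rangle\,.
\end{equation}
\end{proposition}

The relation (\ref{Wronskian}) below and its use for computing cumulants are
due to Prolhac \cite{Prolhac}. We run that argument backwards, from the
integral equation to an eigenvector. No assumption on the completeness of the
Bethe ansatz or on the position of the roots is then needed.

\begin{proof}
By (\ref{EL}), $U$ is supported in $|k|\le\pi/(2\eps)$ and equals
$\Psi_\eps$ times a bounded function which is analytic in $q$. Both sides of
(\ref{latticeformula}) are thus real analytic. It suffices to treat small
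$q\neq0$, with $N$ fixed.

\emph{Step 1. Factorization.} We regard $U$ as a smooth function of
$w=e^{2i\eps k}$ on the unit circle, and write $U=\sum_l\hat U_lw^l$. Then
$\hat U_l=\hat U_{-l}$ and $\hat U_0=2\eps q$. For $|w|\le1/s$ define
\[
A(w)=-\sum_{l\ge1}\frac{\hat U_l\,w^l}{s^{-l}-s^l}\,,\qquad P(w)=e^{A(w)}\,,
\]
and for $|w|\ge s$ define $Q(w)=w^MP(1/w)$. Comparing Fourier coefficients on
$|w|=1$ gives
\begin{align}
\sum_{l\ge1}\hat U_lw^l&=A(sw)-A(w/s)\,,\label{Uplus}\\
V_\eps*U&=\mathrm{const}+A(sw)+A(s/w)\,.\nonumber
\end{align}
Also $\Psi_\eps=2^{-N}(1+w)^Nw^{-M}$. We multiply (\ref{EL}) by
$w^MP(sw)P(s/w)$ and obtain, for $|w|=1$,
\begin{equation}\label{Wronskian}
s^MQ(w/s)P(sw)-\tau^qs^{-M}Q(sw)P(w/s)=\vartheta\,(1+w)^N\,.
\end{equation}
Here $\vartheta\ne0$ is $\zeta$ times a factor with a positive limit as
$q\to0$. Note that $\vartheta\to0$ and $U=O(\vartheta)$.

\emph{Step 2. $Q$ is a polynomial.} Since $P$ has no zeros in $|w|\le1/s$, we
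can rewrite (\ref{Wronskian}) as
\[
Q(sw)=\frac{\tau^{M-q}Q(w/s)P(sw)-\vartheta\,s^M\tau^{-q}(1+w)^N}{P(w/s)}\,.
\]
The right side is holomorphic in $s^2<|w|<1$ and continuous up to the
boundary. It therefore continues $Q$ analytically to $|w|>s^3$. By iteration
$Q$ extends to $\mathbb C\setminus\{0\}$. As $P(0)=1$ and $\tau^{M-q}<1$, the
same recursion shows that $Q$ is bounded near $0$. Hence $Q$ is entire, and
$Q(w)\sim w^M$ at infinity. We conclude that
\[
Q(w)=\prod_{j=1}^M(w-w_j)\,,\qquad P(w)=\prod_{j=1}^M(1-w_jw)\,,
\]
and that (\ref{Wronskian}) holds for all $w$.

\emph{Step 3. The Bethe equations.} The coefficients of $Q(w)-w^M$ are
$O(\vartheta)$, and (\ref{Wronskian}) at $w=0$ gives
$Q(0)(s^M-\tau^qs^{-M})=\vartheta$. Consequently, as $q\to0$ from either side,
the numbers $|\vartheta|^{-1/M}w_j$ converge to $M$ distinct nonzero points of
equal modulus. In particular $w_j\to0$, $w_i\ne\tau w_j$, and the ratios
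$(w_j-\tau w_i)/(w_j-w_i)$, $i\ne j$, stay bounded. Put
$z_j=(1+sw_j)/(1+w_j/s)$. We evaluate (\ref{Wronskian}) at $w=sw_j$ and at
$w=w_j/s$ and divide. The result is
\begin{equation}\label{Bethe}
z_j^N=\tau^q\prod_{i\ne j}\frac{w_i-\tau w_j}{\tau w_i-w_j}\,.
\end{equation}

\emph{Step 4. The eigenvector.} For $x\in\mathbb Z^M$ let
\[
\psi(x)=\sum_{\sigma\in S_M}\ \prod_{i<j}
\frac{w_{\sigma(j)}-\tau w_{\sigma(i)}}{w_{\sigma(j)}-w_{\sigma(i)}}
\ \prod_{i}z_{\sigma(i)}^{x_i}\,.
\]
Equation (\ref{Bethe}) gives (\ref{twist}), term by term. Without the
exclusion rule, $\psi$ would be an eigenfunction with eigenvalue
\begin{equation}\label{energy}
\begin{split}
\mathcal E&=\sum_j\big\{r_+(z_j-1)+r_-(z_j^{-1}-1)\big\}\\
&=-(r_+-r_-)\sum_j\Big\{\frac{w_j}{s+w_j}-\frac{sw_j}{1+sw_j}\Big\}\,.
\end{split}
\end{equation}
The forbidden jumps of two neighboring particles at $x,x+1$ contribute
\[
r_+\psi(\dots,x+1,x+1,\dots)+r_-\psi(\dots,x,x,\dots)
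-(r_++r_-)\psi(\dots,x,x+1,\dots)\,.
\]
In view of the identity
\[
r_+z_iz_j+r_--(r_++r_-)z_j
=\frac{(r_+-r_-)(\tau w_j-w_i)}{s(1+w_i/s)(1+w_j/s)}\,,
\]
the terms of this expression cancel in pairs under the transposition of the
two indices. The pair $x_M,x_1+N$ is reduced to this case by (\ref{twist}).
Thus $\psi$ satisfies the eigenvalue equation.

It remains to see that $\psi\neq0$. As $q\to0$ we have $z_j\to1$ and the
amplitudes stay bounded. Their sum equals $\prod_{i=1}^M(1-\tau^i)/(1-\tau)$
for any distinct $w_j$, by \cite[III.(1.4)]{Macdonald}. So $\psi(x)$ converges
to this nonzero constant. Hence $\mathcal E$ is an eigenvalue, and
$\mathcal E\to0$. At $q=0$ the Perron-Frobenius eigenvalue is $0$ and is
simple. It follows that $\mathcal E=\lambda_N(q)-\omega q$ for small $q$.

\emph{Step 5. The eigenvalue.} Apply $w\frac{d}{dw}$ to (\ref{Uplus}) at
$w=-1$ and compare with (\ref{energy}). This gives
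$\mathcal E=(r_+-r_-)\sum_{l\ge1}(-1)^ll\,\hat U_l$. On the unit circle
$w/(1+w)^2=1/(4\cos^2\eps k)$, and $U=O(|1+w|^2)$. Abel summation therefore
yields
\[
\sum_{l\ge1}(-1)^ll\,\hat U_l
=-\frac\eps2\Big\langle\frac U{\cos^2\eps k}\Big\rangle\,.
\]
Since $r_+-r_-=\eps^{-4}\sinh\eps$, we obtain (\ref{latticeformula}).
\end{proof}

\section{The Continuum Limit}\label{LimitSec}

We use the theorem of Bertini and Giacomin \cite{BG} in the following form.
For each fixed $t>0$, as $N\to\infty$,
\begin{equation}\label{BGconv}
e^{H_t}\to Z(t,0)\quad\text{in distribution,}
\end{equation}
where $Z$ solves (\ref{SHE}) with $Z(0,\cdot)=1$. The periodic version is the
homogeneous case of the main theorem of \cite{CT}. (The length of the circle
is normalized to one there, which plays no role in the proof.)

The exponent $\lambda_N$ is defined by sending $t\to\infty$ first, so we have
to exchange two limits. The next lemma does this for both signs of $q$.

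\begin{lemma}\label{ExchangeLemma}
For $q\in\R$ and $p>1$ there is a constant $C$, independent of $N$ and $t$,
such that
\begin{equation}\label{exchange}
e^{t\lambda_N(q)}\le C\,\big(\E[e^{pqH_t}]\big)^{1/p}\,,\qquad
\E[e^{qH_t/p}]\le C\,e^{t\lambda_N(q)/p}\,.
\end{equation}
\end{lemma}

\begin{proof}
We run all initial conditions with the same Poisson clocks, one of rate $r_+$
for lowering and one of rate $r_-$ for raising the height at each site. This
coupling commutes with the addition of constants. It preserves the order of
two height functions whose difference takes values in $2\eps\mathbb Z$.

Let $h_t^+$ and $h_t^-$ be the maximum and the minimum of
$h(t,\cdot)-h(0,\cdot)$, and let $D_t=h_t^+-h_t^-$. By monotonicity,
\[
h^+_{t+u}\le h^+_t+\tilde h^+_u\,,\qquad h^-_{t+u}\ge h^-_t+\tilde h^-_u\,,
\]
where $\tilde h^\pm_u$ are copies of $h^\pm_u$ independent of the past. Thus
one of the two functions $t\mapsto\E[e^{qh_t^\pm}]$ is submultiplicative and
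the other is supermultiplicative, according to the sign of $q$. Both grow at
rate $\lambda_N(q)-\omega q$, because $D_t$ is bounded for fixed $N$. As
$h_t^-\le h(t,0)\le h_t^+$, it follows that
\begin{equation}\label{sandwich}
\E[e^{qH_t-|q|D_t}]\le e^{t\lambda_N(q)}\le\E[e^{qH_t+|q|D_t}]\,.
\end{equation}

Let $\bar h$ be the height started from a uniformly distributed configuration,
with $\bar h(0,0)=0$. The uniform measure is stationary. So at each time the
increments of $\bar h$ are those of a random walk bridge with $N$ steps of
size $\eps$. By the reflection principle its oscillation has Gaussian tails,
uniformly in $N$. The coupling gives
$|h(t,x)-\bar h(t,x)|\le\osc\bar h(0,\cdot)+\eps$, and therefore
\[
D_t\le\osc\bar h(t,\cdot)+2\osc\bar h(0,\cdot)+3\eps\,.
\]
Hence $\sup_{N,t}\E[e^{aD_t}]<\infty$ for every $a$. Both bounds in
(\ref{exchange}) now follow from (\ref{sandwich}) and H\"older's inequality.
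\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainThm}]
Denote the right side of (\ref{main}) by $G(q)$. We have $\Psi_\eps\le\Psi$
and $|V_\eps'|\le\pi^2/3$. The sum defining $V_\eps$ is a Riemann sum for
(\ref{Vdef}), so $(\Psi_\eps,V_\eps)\to(\Psi,V)$ locally uniformly. On any
compact subinterval of $(-\infty,q_0)$ containing a neighborhood of $0$,
Lemma~\ref{StabLemma} provides analytic families of solutions $U_\eps\to U$.
They vanish at $q=0$ by uniqueness. Proposition~\ref{BetheProp} gives
\[
\lambda_N(q)=\Big(\omega-\frac{\sinh\eps}{2\eps^3}\Big)q
-\frac{\sinh\eps}{2\eps}\Big\langle\frac{\tan^2\eps k}{\eps^2}\,U_\eps\Big\rangle\,.
\]
The first bracket tends to $\frac1{24}-\frac1{12}=-\frac1{24}$. By (\ref{EL})
we have $|U_\eps|\le C\Psi_\eps e^{C|k|}$, and for $N\ge4$ also
$\eps^{-2}\tan^2(\eps k)\Psi_\eps\le k^2e^{-Lk^2/4}$. By dominated
convergence, $\lambda_N(q)\to G(q)$ for all $q<q_0$.

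The second bound in (\ref{exchange}) now shows that
$\sup_N\E[e^{qH_t}]<\infty$ for every $q<q_0$. As this range is open, the
variables $e^{qH_t}$ are uniformly integrable, and (\ref{BGconv}) gives
$\E[e^{qH_t}]\to\E[Z(t,0)^q]$. We let $N\to\infty$ and then $t\to\infty$ in
(\ref{exchange}). For $p$ close to $1$ we get
\[
p\,\lambda(q/p,L)\le G(q)\le\frac1p\,\lambda(pq,L)\,.
\]
Since $\lambda$ is continuous, the limit $p\downarrow1$ gives (\ref{main}).
\end{proof}

\section{The Cumulants}\label{CumSec}

Near $q=0$ we may use $\zeta$ as the parameter, and $U$ is a convergent power
series in $\zeta$. Its coefficients are found recursively from
$U=-\log(1-\zeta\Psi e^{-V*U})$:
\begin{equation}\label{Useries}
U=\zeta\Psi+\zeta^2\Big(\frac12\Psi^2-\Psi\,(V*\Psi)\Big)+O(\zeta^3)\,.
\end{equation}
Eliminating $\zeta$ between $q=\av U$ and (\ref{main}) expresses each $c_j(L)$
through finitely many Gaussian integrals of products of $V$. The first two
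orders give the values predicted in \cite{BD}.

\begin{proposition}
For all $L>0$,
\[
c_1(L)=-\frac1{2L}-\frac1{24}\,,\qquad
c_2(L)=\frac1{L^2}\int_0^\infty t^2e^{-t^2/L}\coth\frac t2\,dt\,.
\]
\end{proposition}

\begin{proof}
Let $a=\av\Psi=(2\pi L)^{-1/2}$, and let $k_1,k_2$ be independent centered
Gaussian variables of variance $1/L$. We write (\ref{main}) as
\[
\lambda(q,L)=-\frac q{24}-\frac q{2L}-\frac12\av{(k^2-L^{-1})U}\,.
\]
By (\ref{Useries}) and Gaussian integration by parts,
\[
\av{(k^2-L^{-1})U}=-\zeta^2\Big(\frac a{4\sqrt2\,L}
+\frac{a^2}{L^2}\,\E[V''(k_1-k_2)]\Big)+O(\zeta^3)\,.
\]
Since $\zeta=q/a+O(q^2)$, this gives $c_1$, and with (\ref{Vdef}) it gives
\[
c_2=\frac{\sqrt\pi}{4\sqrt L}
+\frac2{L^2}\int_0^\infty\frac{t^2e^{-t^2/L}}{e^t-1}\,dt\,.
\]
The first term equals $L^{-2}\int_0^\infty t^2e^{-t^2/L}dt$, and
$1+2/(e^t-1)=\coth(t/2)$.
\end{proof}

\section{The Large Circle Limit}\label{LargeSec}

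The Derrida-Lebowitz function $D(\beta)$ \cite{DL,DA} is defined in parametric
form by means of polylogarithms. For $\zeta\le1$,
\begin{equation}\label{branch1}
\beta=\frac{\Li_{3/2}(\zeta)}{\sqrt{2\pi}}\,,\qquad
D=-\frac{\Li_{5/2}(\zeta)}{2\sqrt{2\pi}}\,.
\end{equation}
This covers $\beta\le\beta_c=\Li_{3/2}(1)/\sqrt{2\pi}$. For $a\ge0$,
\begin{equation}\label{branch2}
\beta=\frac{\Li_{3/2}(e^{-a^2/2})}{\sqrt{2\pi}}+2a\,,\qquad
D=-\frac{\Li_{5/2}(e^{-a^2/2})}{2\sqrt{2\pi}}+\frac{a^3}3\,.
\end{equation}
Here $d\beta/da\ge1$, since $\Li_{1/2}(e^{-a^2/2})\le\sqrt{2\pi}/a$. So
(\ref{branch2}) covers $\beta\ge\beta_c$.

\begin{theorem}\label{DLThm}
For every $\beta\in\R$,
\begin{equation}\label{DLlimit}
\lim_{L\to\infty}L^{3/2}\Big\{\lambda\Big(\frac\beta{\sqrt L},L\Big)
+\frac\beta{24\sqrt L}\Big\}=D(\beta)\,.
\end{equation}
Moreover $L^{(3-j)/2}c_j(L)\to D^{(j)}(0)$ for every $j\ge2$. In particular
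\[
\lim_{L\to\infty}\sqrt L\,c_2(L)=\frac{\sqrt\pi}4\,,\qquad
\lim_{L\to\infty}c_3(L)=\pi\Big(\frac4{3\sqrt3}-\frac34\Big)\,.
\]
\end{theorem}

\begin{proof}
Denote by $D_L(\beta)$ the expression under the limit in (\ref{DLlimit}). In
the variable $x=\sqrt L\,k$, equation (\ref{EL}) keeps its form, with $q$
replaced by $\beta=\sqrt L\,q$ and with data
\[
e^{-x^2/2}\,,\qquad V_L(x)=L^{-1/2}V(x/\sqrt L)\,.
\]
Formula (\ref{main}) becomes $D_L(\beta)=-\frac12\av{x^2U}$. Since
$|V_L'|\le\pi^2/(3L)$, the interaction vanishes in the limit.

The limiting equation has the solutions $U=-\log(1-\zeta e^{-x^2/2})$,
$\zeta<1$. They are nondegenerate: an element of the kernel of $D\Phi$ has
$v=\eta\,e^{U-x^2/2}$, and $\av v=0$ forces $\eta=0$. For these solutions
$\av U$ and $-\frac12\av{x^2U}$ are given by (\ref{branch1}). Apply
Lemma~\ref{StabLemma} on a compact subinterval of $(-\infty,\beta_c)$
containing $0$. For large $L$ it gives a nondegenerate family through $(0,0)$,
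which is therefore the family of Theorem~\ref{MainThm}. This proves
(\ref{DLlimit}) for $\beta<\beta_c$.

The same lemma on a small complex disc around $\beta=0$ gives the convergence
of all derivatives at $0$. The two explicit limits follow by inverting the
series for $\Li_{3/2}$ to third order. The case $\beta\ge\beta_c$ is treated
in Appendix~\ref{app2}.
\end{proof}

\begin{remark}
As $\beta\to\infty$, (\ref{branch2}) gives $D(\beta)\sim\beta^3/24$. Thus
(\ref{DLlimit}) connects the Gaussian fluctuations on the circle with the
exponent $(q^3-q)/24$ of the infinite line.
\end{remark}

\section{Summary and conclusions}

We computed the Lyapunov exponents of the moments of the stochastic heat
equation on a circle of arbitrary length. For negative orders they are
obtained from the free energy of a one-dimensional gas with repulsive pair
interaction. The Euler-Lagrange equation of the gas remains valid for small
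positive orders. It yields all cumulants of the periodic KPZ height and, by a
Legendre transform, the large deviations of the height below its typical
value. For long circles the exponents converge to the Derrida-Lebowitz
function, as predicted in \cite{BD}.

At fixed $L$ and for $q\ge q_0(L)$, we have determined $\lambda(q,L)$ only as
the analytic continuation of (\ref{main}). By Theorem~\ref{AnalyticThm} this
continuation exists along the whole positive axis, and at the positive
integers it gives the energies of the attractive Bose gas, up to sign. We have
not found a single equation which describes it for all $q>0$. The
corresponding formulas on an interval \cite{BLD} are also outside the scope of
our proof.

\appendix

\section{Analyticity of the Lyapunov exponent}\label{app1}

We prove Theorem~\ref{AnalyticThm} by the transfer operator method for
products of random matrices \cite{GLP,Hennion}. The combination of two
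seminorms in Step 3 is modelled on \cite{HM}.

Let $\mathcal P$ be the set of probability measures on the circle, with the
total variation norm. Let $K_j$ be the kernel of the time interval $[j-1,j]$,
and put
\[
S_j=K_j\cdots K_1\,,\qquad R_j=\sup K_j/\inf K_j\,.
\]
We write $|S_j\mu|$ for the total mass and $S_j\cdot\mu=S_j\mu/|S_j\mu|$. Given
$\mu,\mu'\in\mathcal P$, let $d=\|\mu-\mu'\|$ and
$r=\exp\sup|\log(K_1\mu/K_1\mu')|$. Then for $j\ge1$
\begin{equation}\label{ratio}
r^{-1}\le S_j\mu/S_j\mu'\le r\,,\qquad r\le\min(R_1,1+R_1d)\,.
\end{equation}
By Birkhoff's theorem \cite{Birkhoff}, $K_i$ contracts the Hilbert projective
metric by a factor at most $(R_i-1)/(R_i+1)$. On probability densities the
total variation norm is at most twice this metric. Hence
\begin{equation}\label{contraction}
\|S_j\cdot\mu-S_j\cdot\mu'\|\le4d\,R_1\prod_{i=2}^j(1-R_i^{-1})\,.
\end{equation}
Let $\mathcal B$ be the Banach space of Lipschitz functions on $\mathcal P$.
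By (\ref{kernelbound}), (\ref{ratio}) and (\ref{contraction}), the operators
\[
T_q\psi(\mu)=\E\big[|K_1\mu|^q\,\psi(K_1\cdot\mu)\big]
\]
are bounded on $\mathcal B$ and entire in $q$. In Steps 1 to 3 we fix a real
$q$.

\emph{Step 1. Growth.} Let $a_j=T_q^j1(\mu_0)$, with $\mu_0$ uniform. The
function $K_1\mu$ lies between the constants $\inf K_1$ and $\sup K_1$, which
are independent of the later kernels. Therefore $T_q^{j+1}1(\mu)\asymp a_j$,
where $\asymp$ means that the ratio is bounded above and below uniformly in
$j$ and $\mu$. It follows that $a_{i+j}\asymp a_ia_j$. By Fekete's lemma there
is a real $\lambda$ with $T_q^j1(\mu)\asymp e^{j\lambda}$.

\emph{Step 2. A positive eigenfunction.} Let $\varphi_j=e^{-j\lambda}T_q^j1$.
Conditioning on $K_1$ and using (\ref{ratio}), we get
\[
|\varphi_j(\mu)-\varphi_j(\mu')|\le C\,\E\big[(r^{|q|}-1)|K_1\mu|^q\big]\,.
\]
The right side tends to $0$ when $\mu'\to\mu$ weakly, because $K_1$ is
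continuous. The set $\mathcal P$ is weakly compact. So a subsequence of the
Ces\`aro means of $\varphi_j$ converges uniformly to a function
$\varphi\asymp1$ with $T_q\varphi=e^\lambda\varphi$. The same estimate shows
that $\varphi\in\mathcal B$. We extend $\varphi$ to all nonzero finite
measures by homogeneity of degree $q$. Like each $\varphi_j$, it is increasing
if $q\ge0$ and decreasing if $q\le0$.

\emph{Step 3. Spectral gap.} The Markov operator
$\Pi\psi=e^{-\lambda}\varphi^{-1}T_q(\varphi\psi)$ satisfies
\[
\Pi^j\psi(\mu)=\E[\Theta_j(\mu)\,\psi(S_j\cdot\mu)]\,,\qquad
\Theta_j(\mu)=e^{-j\lambda}\frac{\varphi(S_j\mu)}{\varphi(\mu)}\,,
\]
and $\Theta_j(\mu)$ is a martingale of mean one. By monotonicity,
$\varphi(S_j\mu)/\varphi(S_j\mu')$ lies between $r^{-|q|}$ and $r^{|q|}$. We
condition on $K_1$ and use the two bounds on $r$ in (\ref{ratio}). This gives
constants $C,\delta>0$, independent of $j,\mu,\mu'$, such that
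\[
\E|\Theta_j(\mu)-\Theta_j(\mu')|\le Cd\,,\qquad
\E\min(\Theta_j(\mu),\Theta_j(\mu'))\ge\delta\,.
\]
Together with (\ref{contraction}), these imply for real $\psi$
\begin{equation}\label{twonorms}
\begin{split}
\osc\Pi^j\psi&\le(1-\delta)\osc\psi+8\gamma_j\Lip\psi\,,\\
\Lip\Pi^j\psi&\le\tfrac12C\osc\psi+4\gamma_j\Lip\psi\,,
\end{split}
\end{equation}
where $\gamma_j=\sup_\mu\E[\Theta_j(\mu)R_1\prod_{i=2}^j(1-R_i^{-1})]$.

We claim that $\gamma_j\to0$. Let $\mathcal A_j$ be the event that more than
half of $R_2,\dots,R_j$ exceed a number $R$. Then
$\mathbb P(\mathcal A_j)\le2^j\,\mathbb P(R_1>R)^{(j-1)/2}$. By
(\ref{kernelbound}) and independence, $\E[\Theta_j^2R_1^2]\le C_1^j$, with
$C_1$ independent of $R$. For $R$ large, the Cauchy-Schwarz inequality shows
that the contribution of $\mathcal A_j$ to $\gamma_j$ tends to $0$. The
complement contributes at most
$(1-R^{-1})^{(j-1)/2}\sup_\mu\E[\Theta_1(\mu)R_1]$. This proves the claim.

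By (\ref{twonorms}), for large $j$ the operator $\Pi^j$ is a strict
contraction for the seminorm $\osc\psi+(\delta/C)\Lip\psi$, which is
equivalent to the norm of $\mathcal B$ modulo constants. Hence $e^\lambda$ is
a simple eigenvalue of $T_q$, and the rest of the spectrum lies in a disc of
smaller radius. The spectral projection is $\lim_je^{-j\lambda}T_q^j$, so it
preserves positivity.

\emph{Step 4. Perturbation.} Write $t=j+u$ with $j$ an integer and $1\le u<2$.
For complex $q$,
\[
\E[Z(t,0)^q]=T_q^j\psi_{u,q}(\mu)\,,\qquad
\psi_{u,q}(\mu)=\E\big[\big((K^{(u)}\mu)(0)\big)^q\big]\,,
\]
where $\mu=Z(0,\cdot)$. The map $q\mapsto\psi_{u,q}\in\mathcal B$ is entire
and locally bounded, uniformly in $u$. For real $q$ we have
$\psi_{u,q}\asymp1$, so (\ref{lambdadef}) holds with the $\lambda$ of Step 1.

By analytic perturbation theory \cite[Ch.~VII]{Kato}, the simple eigenvalue
and its projection are holomorphic in a complex neighborhood of each real
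point, and the gap persists there. In a small such neighborhood,
$\E[Z(t,0)^q]=e^{t\lambda(q)}B_t(q)$ with $\lambda$ holomorphic and with
$\log B_t$ holomorphic and bounded uniformly for large $t$. This proves
analyticity. Cauchy's estimates at $q=0$ give the statement on the cumulants.
The large deviations principle follows from the G\"artner-Ellis theorem
\cite[Theorem~2.3.6]{DZ}. \qed

\section{The second branch of the scaling function}\label{app2}

We prove (\ref{DLlimit}) for $\beta\ge\beta_c$. At $\beta_c$ two zeros of
$1-\zeta e^{-x^2/2}$ reach the real axis. We continue the solution through
this point by using the position $i\kappa$ of one zero as the parameter.

Fix $\kappa_1>1$. Let $\mathcal W$ be the Banach space of even holomorphic
functions on the strip $|\im x|<\kappa_1+2$ with finite norm
$\|W\|=\sup|W(x)|/(1+|x|)$. For $W$ in a small ball of $\mathcal W$ and
$\kappa$ in a small complex neighborhood of $[-\kappa_1,\kappa_1]$, put
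\[
Y(x)=\exp\Big\{-\frac{x^2+\kappa^2}2-W(x)+W(i\kappa)\Big\}\,.
\]
As $W$ is a holomorphic function of $x^2$, Cauchy's estimates give
\[
W(x)-W(i\kappa)=(x^2+\kappa^2)\,O(\|W\|)\,,\qquad|\im x|\le1\,.
\]
Consequently $|Y|<1$ on $\R$ if $|\kappa|\ge\frac18$, and also if $\kappa$ is
real and nonzero. If $|\kappa|<\frac14$, the only zeros of $1-Y$ in
$|\im x|\le\frac12$ are $\pm i\kappa$.

Let $\phi$ be even and holomorphic in the strip, with polynomial growth. For
real $\kappa\ne0$ define
\[
\mathcal M_{\kappa,W}(\phi)=-\av{\phi\log(1-Y)}
-2\cdot\mathbf 1_{\{\kappa<0\}}\int_0^{\kappa}\phi(iu)\,du\,.
\]
This extends holomorphically in $(\kappa,W)$ to the region
$|\kappa|>\frac18$ of our neighborhood. For $0<|\kappa|<\frac14$ we integrate
by parts and move the contour across the pole at $i|\kappa|$. With $\phi_1$
the odd primitive of $\phi$, the result for both signs of $\kappa$ is
\[
\mathcal M_{\kappa,W}(\phi)=-\int_{\R+i/2}\frac{\phi_1Y'}{1-Y}\,\frac{dx}{2\pi}
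-\int_0^\kappa\phi(iu)\,du\,.
\]
So $\mathcal M_{\kappa,W}(\phi)$ is holomorphic near $\kappa=0$ as well.

Consider the fixed point equation
\begin{equation}\label{fixedpoint}
W(x)=\mathcal M_{\kappa,W}(\phi_x)\,,\qquad
\phi_x(x')=\tfrac12\{V_L(x-x')+V_L(x+x')\}\,.
\end{equation}
By (\ref{Vdef}), $V$ is holomorphic in $|\im k|<1$ and $|V(k)|\le C|k|$ for
$|\im k|\le\frac12$. For large $L$ we therefore have
$|\phi_x(x')|\le C(|x|+|x'|)/L$ for $x,x'$ in the strip. The right side of
(\ref{fixedpoint}) is then a holomorphic map of norm $O(1/L)$ on a fixed ball
of $\mathcal W$, and so it is a contraction on a smaller ball. Its fixed point
$W_\kappa$ is analytic in $\kappa$, has norm $O(1/L)$, and is real on $\R$ for
real $\kappa$.

For $\kappa\in[\frac12,1]$, the function $U=-\log(1-Y)$ built from $W_\kappa$
satisfies $V_L*U=W_\kappa$. Hence it solves the rescaled equation (\ref{EL}),
with $\zeta=\exp(-\kappa^2/2+W_\kappa(i\kappa))$. As $L\to\infty$ it converges
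in $X$ to $-\log(1-e^{-(x^2+\kappa^2)/2})$, uniformly in $\kappa$. By the
uniqueness in Lemma~\ref{StabLemma}, for large $L$ it is the solution used in
Section~\ref{LargeSec}. Therefore
\begin{equation}\label{continued}
D_L\big(\mathcal M_{\kappa,W_\kappa}(1)\big)
=-\tfrac12\,\mathcal M_{\kappa,W_\kappa}(x^2)
\end{equation}
for $\kappa\in[\frac12,1]$. By Theorem~\ref{AnalyticThm} both sides are real
analytic in $\kappa$. So (\ref{continued}) holds on all of
$[-\kappa_1,\kappa_1]$.

As $L\to\infty$, the two functionals in (\ref{continued}) converge uniformly
in $\kappa$ to their values at $W=0$. For $\kappa>0$ these values are given by
(\ref{branch1}) with $\zeta=e^{-\kappa^2/2}$, and for $\kappa=-a\le0$ they are
given by (\ref{branch2}). The limiting $\beta$ is continuous and strictly
decreasing in $\kappa$. By the intermediate value theorem,
$D_L(\beta)\to D(\beta)$ for every $\beta$ in the interior of its range. Since
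$\kappa_1$ is arbitrary, this completes the proof of Theorem~\ref{DLThm}. \qed

\end{document}
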